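\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\vol}{\operatorname{vol}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{definition}[equation]{Definition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}

\begin{document}

\title[The generalized Lichnerowicz problem]{Conformally Invariant Forms and the Generalized Lichnerowicz Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A self-map of a manifold is uniformly quasiregular if its iterates have uniformly bounded distortion. We determine the closed oriented manifolds of dimension $n \ge 3$ that carry such a map of degree greater than one. They are the quasiregular quotients of $\R^n$ by crystallographic groups, and the manifolds whose universal cover is a rational homology sphere. Outside of the second class, we show that every such map is of Latt\`es type.
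\end{abstract}
\maketitle

\section{Introduction}

If $M$ is a closed connected oriented Riemannian manifold of dimension $n \ge 3$ then the analogs on $M$ of rational maps are the uniformly quasiregular maps $f : M \rightarrow M$, introduced by Iwaniec and Martin \cite{IM1}. They are the quasiregular maps that preserve some bounded measurable conformal structure. The {\em generalized Lichnerowicz problem} asks which manifolds $M$ carry such a map of degree greater than one \cite{BHM,MMP}.

In this paper we solve the problem. Say that $M$ is a {\em Euclidean quotient} if there is a quasiregular map from $\R^n$ onto $M$ whose fibers are the orbits of a crystallographic group. Our main result, Proposition \ref{main}, is that {\em $M$ carries a uniformly quasiregular map of degree greater than one if and only if $M$ is a Euclidean quotient or the universal cover of $M$ is a rational homology sphere. If the universal cover is not a rational homology sphere then every such map is of Latt\`es type, i.e. is induced by a similarity of $\R^n$.} Here a rational homology sphere is understood to be closed. It follows that, up to homeomorphism, the simply-connected $4$-manifolds which occur are $S^4$, $\C P^2$ and $S^2 \times S^2$.

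The problem was previously solved for space forms by Martin, Mayer and Peltonen \cite{MMP}, and in dimension three by Kangaslampi \cite{Kl}. Maps of Latt\`es type were constructed in \cite{AKP,Ma}. In the other direction, Kangasniemi proved that $b_k(M) \le \binom{n}{k}$ \cite{K1} and ruled out $(S^2 \times S^2) \# (S^2 \times S^2)$ \cite{K2}. A weaker condition on $M$ is that it receive a nonconstant quasiregular map from $\R^n$. For smooth simply-connected $4$-manifolds this is equivalent to $b^{\pm}_2(M) \le 3$, by work of Heikkil\"a-Pankka \cite{HP} and Piergallini-Zuddas \cite{PZ}.

As for the maps, Martin and Mayer conjectured that a uniformly quasiregular map of $S^n$ whose Julia set has positive measure is of Latt\`es type. They proved this when the conical points have positive measure \cite{MM}. Kangasniemi and Pankka showed that the Julia set always has positive measure if $M$ is not a rational homology sphere \cite{KP}. Our result gives the Latt\`es conclusion on all such manifolds. It does not decide the conjecture on $S^n$.

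Our starting point is the idea by which Lott \cite{Lott} constructs K-cycles on limit sets, building on \cite{CST,DS}. In dimension $2k$, the $L^2$-norm of a $k$-form is conformally invariant, and the closure of the exact forms is unaffected by a bounded measurable change of conformal structure. Hence conformal dynamics commutes exactly with the passage to harmonic representatives. In Section \ref{forms} we apply this with the iterates of $f$ in place of a Kleinian group, using the $L^{n/k}$-norm when $n \neq 2k$. The outcome is an absolutely continuous measure $\mu$ with $f^* \mu = \deg(f) \, \mu$. Apart from a passage to finite covers, the existence of $\mu$ is due to Kangasniemi \cite{K1}, following \cite{KP}. We include a short proof.

In Section \ref{flat} we show that the conformal structure and the measure $\mu$ together make $M$ into a flat orbifold. We rescale the iterates of $f$ at a point of approximate continuity, as in \cite{MM,Tu}. The new point is that $\mu$ makes the rescaled iterates into a normal family, so that no hypothesis about conical points is needed. There are analogous results in holomorphic dynamics, due to Zdunik \cite{Zd} and Berteloot-Dupont \cite{BD}.

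Section \ref{branched} deals with the case in which there is no cohomology to use. We show that any simply-connected PL rational homology sphere of dimension $n \ge 4$ is the base of a branched covering by $S^n$. The proof uses the construction of Alexander \cite{Al} and a higher-dimensional form of the Montesinos trick \cite{Mo}. The closest earlier result that we know is the theorem of Edmonds on deforming maps of $3$-manifolds to branched coverings \cite{Ed}. In Section \ref{class} we put the two cases together.

\section{Quasiregular maps and the invariant conformal structure}

Throughout, $M$ is a closed connected oriented manifold of dimension $n \ge 3$, with a smooth Riemannian metric $g_0$ and volume form $d\vol$.

A continuous map $\phi$ between oriented Riemannian $n$-manifolds is {\em $K$-quasiregular} if it lies in $W^{1,n}_{loc}$ and $|D\phi|^n \le K J_\phi$ almost everywhere. Here $|D\phi|$ is the operator norm and $J_\phi$ is the Jacobian. The {\em branch set} $B_\phi$ is the closed set on which $\phi$ is not a local homeomorphism. We use the following standard facts \cite{IM2,Ri}. In the first two, $\phi$ is nonconstant and has connected domain.

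\begin{itemize}
\item[(Q1)] The map $\phi$ is open and discrete, with positive local degrees. The set $B_\phi$ has measure zero and topological dimension at most $n-2$. Local inverses of $\phi$ are $K^{n-1}$-quasiregular.
\item[(Q2)] The map $\phi$ is differentiable with $J_\phi > 0$ almost everywhere. Images and preimages of null sets are null, and the chain rule and change-of-variables formula hold.
\item[(Q3)] A locally uniform limit of $K$-quasiregular maps is $K$-quasiregular, possibly constant. The convergence is also weak in $W^{1,n}_{loc}$, and the Jacobians converge weakly as measures.
\item[(Q4)] A $1$-quasiregular homeomorphism between domains in $\R^n$ is the restriction of a M\"obius transformation.
\end{itemize}

If $\mu = \rho \, d\vol$ is a measure on the target then $\phi^* \mu$ denotes the measure with density $(\rho \circ \phi) J_\phi$.

A map $f : M \rightarrow M$ is {\em uniformly quasiregular} if there is some $K$ so that each iterate $f^m$ is $K$-quasiregular. Until the end of Section \ref{flat} we fix such a map, of degree $\lambda^n$ with $\lambda > 1$.

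\begin{definition} \label{lattes}
The manifold $M$ is a Euclidean quotient if there are a discrete cocompact subgroup $\Gamma \subset \Isom^+(\R^n)$ and a surjective quasiregular map $\phi : \R^n \rightarrow M$ whose fibers are the $\Gamma$-orbits. The map $f$ is of Latt\`es type if, for some such $\phi$, there is a similarity $A$ of $\R^n$ with $f \circ \phi = \phi \circ A$.
\end{definition}

The next lemma is due to Iwaniec and Martin \cite{IM1}, after Tukia \cite{Tu}.

\begin{lemma} \label{structure}
There is a measurable Riemannian metric $g$, uniformly equivalent to $g_0$ and with the same volume form, whose conformal class satisfies $f^*[g] = [g]$ almost everywhere.
\end{lemma}
\begin{proof}
The conformal structures on $T_xM$ form a symmetric space of nonpositive curvature. For almost every $x$, the points $c_m(x) = ((f^m)^*[g_0])(x)$ lie within a fixed distance of $[g_0](x)$. Let $[g](x)$ be the unique minimizer of $c \mapsto \limsup_m \operatorname{dist}(c, c_m(x))$. It is measurable in $x$ and at a bounded distance from $[g_0](x)$. Pullback by $Df(x)$ is an isometry that sends $c_m(f(x))$ to $c_{m+1}(x)$. Hence it sends $[g](f(x))$ to $[g](x)$.
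\end{proof}

\section{Conformally invariant forms} \label{forms}

In this section we associate a canonical form to each cohomology class of $M$, in a way that commutes with $f$. We then use these forms to construct a measure.

Given $0 < k < n$, put $p = n/k$. The norm on $L^p(M; \Lambda^k)$, computed using $g$, only depends on $[g]$. Let $Z^k$ and $B^k$ be the closures in this space of the smooth closed forms and the smooth exact forms. Smoothing with the heat operator of $g_0$ shows that $Z^k$ consists of all weakly closed $L^p$-forms, and that $Z^k/B^k = \HH^k(M; \R)$. We give $\HH^k(M; \R)$ the quotient norm.

By uniform convexity, each class $c$ has a unique representative $\omega_c \in Z^k$ of least norm, and $\omega_c$ depends continuously on $c$. Put
\begin{equation}
S\omega = |\omega|^{p-2} * \omega \in L^{\frac{n}{n-k}}(M; \Lambda^{n-k}),
\end{equation}
where the norm and Hodge star are those of $g$, and $S\omega = 0$ where $\omega = 0$. By convexity, an element $\omega \in Z^k$ has least norm in its class if and only if $\int_M d\alpha \wedge S\omega = 0$ for all smooth $\alpha$, i.e. if and only if $S\omega \in Z^{n-k}$. If $n = 2k$ then these are the $L^2$-harmonic forms considered in \cite[Section 7]{Lott}.

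\begin{lemma} \label{commute}
Let $h : M \rightarrow M$ be a nonconstant quasiregular map with $h^*[g] = [g]$. Then $h^*$ induces a linear map on $\HH^k(M; \R)$, and
\begin{equation} \label{pull}
h^* \omega_c = \omega_{h^* c}, \qquad
h^* \left( |\omega_c|^p \, d\vol \right) = |\omega_{h^*c}|^p \, d\vol.
\end{equation}
\end{lemma}
\begin{proof}
Almost everywhere, $Dh$ is a positive multiple of an orientation-preserving $g$-isometry. As $kp = n$ and $k(p-1) = n-k$, it follows that
\begin{equation}
|h^* \omega|^p \, d\vol = h^*(|\omega|^p \, d\vol), \qquad S h^* \omega = h^* S \omega.
\end{equation}
In particular $\| h^* \omega \|^p = \deg(h) \| \omega \|^p$, so $h^*$ is bounded.

Choose smooth maps $h_i$ that converge to $h$ uniformly and in $W^{1,n}$. If $\omega$ is smooth then $h_i^* \omega \rightarrow h^* \omega$ in $L^p$. Hence $h^*$ preserves $Z^k$ and $B^k$, and similarly $Z^{n-k}$. Thus $h^* \omega_c \in Z^k$ and $S h^* \omega_c \in Z^{n-k}$, which proves the lemma.
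\end{proof}

\begin{proposition} \label{measure}
If the universal cover of $M$ is not a rational homology sphere then there is a probability measure $\mu = \rho \, d\vol$ on $M$ with
\begin{equation} \label{balanced}
f^* \mu = \lambda^n \mu.
\end{equation}
\end{proposition}
\begin{proof}
We first note that some finite cover of $M$ has nonzero real cohomology in a degree $k$ with $0 < k < n$. If $\pi_1(M)$ is finite then this is the hypothesis. In any case, the existence of $f$ implies that there is a nonconstant quasiregular map $\R^n \rightarrow M$ \cite{Kl}. Hence $\pi_1(M)$ has polynomial growth \cite[Chapter X]{VSC} and is virtually nilpotent \cite{Gr}. If it is infinite then some finite cover has positive first Betti number.

Let $N$ be the degree of such a cover. The intersection of all subgroups of $\pi_1(M)$ of index at most $N$ is normal, has finite index and is preserved by every endomorphism. Let $M'$ be the corresponding cover, with the lift of $g$. Then $\HH^k(M'; \R) \neq 0$, and $f$ lifts to a map $f'$ of degree $\lambda^n$ that preserves $[g]$.

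Let $G$ be the compact group of linear isometries of the normed space $\HH^k(M'; \R)$. By Lemma \ref{commute}, it contains $\lambda^{-k} (f')^*$ and the maps induced by deck transformations. Choose $c \neq 0$ and put
\begin{equation}
\mu' = \left( \int_G |\omega_{uc}|^p \, du \right) d\vol,
\end{equation}
where $du$ is Haar measure. From (\ref{pull}), $\mu'$ is invariant under deck transformations and $(f')^* \mu' = \lambda^n \mu'$. Hence it descends to $M$, where we normalize it to have mass one.
\end{proof}

\section{From the measure to a flat structure} \label{flat}

In this section we assume that there is a probability measure $\mu = \rho \, d\vol$ satisfying (\ref{balanced}). We make no assumption on the topology of $M$. We show that $f$ is of Latt\`es type.

We note that $\mu$ is $f$-invariant, as
$\mu(f^{-1}E) = \lambda^{-n} \int_M ((1_E \, \rho) \circ f) \, J_f \, d\vol = \mu(E)$.

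\subsection{An energy estimate}

In this subsection we show that $\phi^* \mu$ controls the energy of a quasiregular map $\phi$, even though $\rho$ is not known to be bounded below.

\begin{lemma} \label{energy}
Given $K$, there is some $C < \infty$ with the following property. If $\Omega \subset \R^n$ is a domain, $\phi : \Omega \rightarrow M$ is nonconstant and $K$-quasiregular, and $\eta \in C^\infty_c(\Omega)$ is nonnegative, then
\begin{equation}
\int_\Omega \eta^n \, |D\phi|^n \: \le \: C \int_\Omega \eta^n \, d(\phi^* \mu) + C \int_\Omega |\nabla \eta|^n.
\end{equation}
\end{lemma}
\begin{proof}
Let $\sigma : M \rightarrow [0,1]$ be smooth, with average value $a$. Using the Green's operator of $g_0$, we can write $(a - \sigma) \, d\vol = d\alpha$ with $|\alpha|$ bounded by a constant that only depends on $M$. Pulling back and integrating by parts gives
\begin{equation} \label{parts}
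a \int_\Omega \eta^n J_\phi \: \le \: \int_\Omega \eta^n (\sigma \circ \phi) J_\phi + C' \int_\Omega \eta^{n-1} |\nabla \eta| \, |D\phi|^{n-1}.
\end{equation}
By (Q2) and dominated convergence, (\ref{parts}) holds for any measurable $\sigma : M \rightarrow [0,1]$. Take $\sigma = \min(\rho, 1)$, for which $a > 0$. The lemma follows from $|D\phi|^n \le K J_\phi$ and Young's inequality.
\end{proof}

\begin{lemma} \label{small}
There are $\epsilon_0, C > 0$, depending only on $M$, so that if $\phi : B(y, 2r) \rightarrow M$ is a nonconstant quasiregular map with $\int |D\phi|^n \le \epsilon \le \epsilon_0$ then $\phi(B(y,r))$ has diameter at most $C \epsilon^{1/n}$.
\end{lemma}
\begin{proof}
By Fubini's theorem and the Sobolev inequality on spheres, there is some $t \in (r, 2r)$ so that $\phi(\partial B(y,t))$ lies in a closed ball $D \subset M$ of radius $C' \epsilon^{1/n}$. As $\phi$ is open, the boundary of $\phi(B(y,t))$ lies in $D$. If $\epsilon_0$ is small then $M - D$ is connected, so it is either contained in $\phi(B(y,t))$ or disjoint from it. The first case is impossible for small $\epsilon_0$, since $\phi(B(y,t))$ has volume at most $\epsilon$.
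\end{proof}

\subsection{The rescaled iterates}

In this subsection we construct a map from $\R^n$ to $M$ that pulls back both $[g]$ and $\mu$ to their Euclidean counterparts.

\begin{lemma} \label{point}
There is a Lebesgue point $x$ of $\rho$ and $g$ such that $\rho(x) > 0$ and
\begin{equation} \label{nonzero}
\limsup_{m \rightarrow \infty} \int_{B(x, \lambda^{-m})} J_{f^m} \, d\vol > 0.
\end{equation}
\end{lemma}
\begin{proof}
Let $v_n$ be the volume of the Euclidean unit ball. Given $T > 0$, put
\[
h_m(x) = \lambda^{mn} \, \mu \left( B(x, \lambda^{-m}) \cap \{ \rho \circ f^m > T \} \right).
\]
By Fubini's theorem and the invariance of $\mu$, we have $\int_M h_m \, d\vol \le C \mu \{ \rho > T \}$, with $C$ independent of $m$ and $T$. Choose $T$ so that the right-hand side is less than $v_n = \int_M v_n \, \rho \, d\vol$. By Fatou's lemma, $\liminf_m h_m(x) < v_n \, \rho(x)$ on a set of positive measure. Let $x$ be a Lebesgue point of $\rho$ and $g$ in this set. Then $\rho(x) > 0$.

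From (\ref{balanced}), $T J_{f^m} \ge \lambda^{mn} \rho$ almost everywhere on $\{ \rho \circ f^m \le T \}$. Hence
\[
T \int_{B(x, \lambda^{-m})} J_{f^m} \, d\vol \: \ge \: \lambda^{mn} \mu(B(x, \lambda^{-m})) - h_m(x).
\]
The first term on the right tends to $v_n \, \rho(x)$, which gives (\ref{nonzero}).
\end{proof}

\begin{proposition} \label{limit}
There is a nonconstant quasiregular map $\phi : \R^n \rightarrow M$ such that $\phi^*[g]$ is the Euclidean conformal structure and $\phi^* \mu$ is Lebesgue measure.
\end{proposition}
\begin{proof}
Let $x$ be as in Lemma \ref{point}. Choose a smooth oriented local parametrization $\kappa$ with $\kappa(0) = x$ so that, at the origin, $\kappa^*[g]$ is Euclidean and the density $\widetilde{\rho}$ of $\kappa^* \mu$ equals one. Put
\begin{equation}
\phi_m(y) = f^m(\kappa(\lambda^{-m} y)).
\end{equation}
These maps are quasiregular with a common constant, on balls that exhaust $\R^n$. By (\ref{balanced}), the density of $\phi_m^* \mu$ is $\widetilde{\rho}(\lambda^{-m} y)$, which tends to one in $L^1_{loc}$. By Lemma \ref{structure}, $(\phi_m^*[g])(y) = (\kappa^*[g])(\lambda^{-m} y)$. These conformal structures are uniformly bounded and tend to the Euclidean one locally in measure.

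Given $y \in \R^n$ and $\epsilon > 0$, a logarithmic cutoff gives a function $\eta$ that equals one near $y$, with $\int \eta^n + \int |\nabla \eta|^n < \epsilon$. By Lemmas \ref{energy} and \ref{small}, there is a neighborhood of $y$ whose image under $\phi_m$ has diameter $O(\epsilon^{1/n})$ for all large $m$. Thus the maps are equicontinuous. Pass to a subsequence that realizes the upper limit in (\ref{nonzero}) and converges locally uniformly to a map $\phi$. By (Q3) and (\ref{nonzero}), $\phi$ is quasiregular and nonconstant.

As $B_\phi$ is null, it suffices to identify the pullbacks near a point $y \notin B_\phi$. Let $D$ be a closed ball around $y$ on which $\phi$ is injective, with inverse $\psi$. Let $V$ be a small ball around $\phi(y)$ with $\overline{V} \subset \phi(\Int(D))$. For large $m$, the map $\phi_m \big|_D$ has degree one over $\overline{V}$. By (Q1), it has an inverse $\psi_m : V \rightarrow D$. The maps $\psi_m$ are quasiregular with a common constant and converge uniformly to $\psi$.

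If $\chi \in C_c(\psi(V))$ then for large $m$,
\[
\int_V \chi \circ \psi_m \, d\mu = \int_{\R^n} \chi \, d(\phi_m^* \mu).
\]
In the limit, $\int_V \chi \circ \psi \, d\mu = \int_{\R^n} \chi$. Hence $\phi^* \mu$ is Lebesgue measure on $\psi(V)$.

Let $| \cdot |_g$ be the operator norm from $g$ to the Euclidean metric. We have $|D\psi_m|_g^n = (K_m \circ \psi_m) J_{\psi_m}$, where $K_m$ is the distortion of the identity map from $\phi_m^*[g]$ to the Euclidean structure. The functions $K_m$ are uniformly bounded and tend to one in measure on $D$. By (Q3), weak lower semicontinuity and the fact that $\psi(\partial V)$ is null,
\[
\int_V |D\psi|_g^n \, d\vol \: \le \: \liminf_{m \rightarrow \infty} \int_{\psi_m(V)} K_m \: \le \: \vol(\psi(\overline{V})) \: = \: \int_V J_\psi \, d\vol.
\]
Pointwise we have $|D\psi|_g^n \ge J_\psi > 0$, with equality only if $D\psi$ is conformal from $[g]$ to the Euclidean structure. The proposition follows.
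\end{proof}

\subsection{The crystallographic group}

In this subsection we show that the map $\phi$ of Proposition \ref{limit} is a quotient map.

\begin{lemma} \label{unique}
Let $\phi_1, \phi_2 : \R^n \rightarrow M$ be nonconstant quasiregular maps that pull back $[g]$ to the Euclidean structure, and $\mu$ to positive constant multiples of Lebesgue measure. Suppose that $\phi_1(y_1) = \phi_2(y_2)$, with $y_i \notin B_{\phi_i}$. Then there is an orientation-preserving similarity $A$ with $A y_1 = y_2$ and $\phi_1 = \phi_2 \circ A$.
\end{lemma}
\begin{proof}
By (Q4), the germ $\phi_2^{-1} \circ \phi_1$ that sends $y_1$ to $y_2$ is a M\"obius transformation. Its Jacobian is constant, so it is a similarity $A$. Put $\phi_3 = \phi_2 \circ A$. By (Q1), $\Omega = \R^n - (B_{\phi_1} \cup B_{\phi_3})$ is connected and dense. Let $U \subset \Omega$ be the open set of points near which $\phi_1 = \phi_3$. It contains $y_1$. If $z \in \Omega \cap \overline{U}$ then $\phi_1(z) = \phi_3(z)$. On a ball around $z$, the map $\phi_3^{-1} \circ \phi_1$ is a M\"obius transformation that is the identity on a nonempty open set. Hence $z \in U$. Thus $U = \Omega$, and $\phi_1 = \phi_3$ by continuity.
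\end{proof}

\begin{proposition} \label{rigid}
If there is an absolutely continuous probability measure satisfying (\ref{balanced}) then $f$ is of Latt\`es type.
\end{proposition}
\begin{proof}
Put $\Gamma = \{ \gamma \in \Isom^+(\R^n) \: : \: \phi \circ \gamma = \phi \}$. This is a closed subgroup with discrete orbits, so it is discrete.

Suppose that $\phi(y) = \phi(y')$. As $\phi$ is open and $\phi(B_\phi)$ is null, there are sequences $y_i \rightarrow y$ and $y_i' \rightarrow y'$ outside of $B_\phi$ with $\phi(y_i) = \phi(y_i')$. Lemma \ref{unique} gives similarities $\gamma_i$ with $\gamma_i y_i = y_i'$ and $\phi \circ \gamma_i = \phi$. They preserve Lebesgue measure, so they lie in $\Gamma$. A subsequence converges to an element of $\Gamma$ that sends $y$ to $y'$. Thus the nonempty fibers of $\phi$ are the $\Gamma$-orbits.

It follows that $\R^n/\Gamma$ has volume $\mu(\phi(\R^n)) \le 1$. A discrete group of Euclidean isometries acts cocompactly on some invariant affine subspace. Hence finite covolume implies that $\Gamma$ is cocompact. Then $\phi(\R^n)$ is compact and open, so it equals $M$.

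Finally, $f \circ \phi$ pulls back $[g]$ to the Euclidean structure and $\mu$ to $\lambda^n$ times Lebesgue measure. Applying Lemma \ref{unique} to $f \circ \phi$ and $\phi$, over a point outside of the images of their branch sets, gives $f \circ \phi = \phi \circ A$.
\end{proof}

\section{Branched coverings of rational homology spheres} \label{branched}

In this section we work with closed oriented PL manifolds of dimension $n \ge 4$. We use general position, regular neighborhoods and the disk theorem as in \cite{Hu}.

Call a PL map between oriented manifolds of the same dimension {\em positive} if, for some triangulation of the source, it is an orientation-preserving embedding on each top-dimensional simplex. A positive simplicial map between closed manifolds is a covering over the complement of the $(n-2)$-skeleton.

Let $N_r$ be the connected sum of $r$ copies of $S^1 \times S^{n-1}$, with $N_0 = S^n$. By a {\em $0$-surgery} we mean the removal of the interiors of two disjoint balls, followed by a gluing of the boundary spheres that is compatible with the orientation. The class of disjoint unions of manifolds $N_r$ is closed under $0$-surgery.

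Starting from a map $S^n \rightarrow X$, we first remove its folds at the cost of adding handles to $S^n$. We then remove the handles.

\subsection{Removing the folds}

In this subsection we cancel the negatively oriented simplices of a map against spare sheets, which come from other copies of the same map.

\begin{proposition} \label{folds}
If $X$ is connected and there is a map $S^n \rightarrow X$ of positive degree then there is a positive map $N_r \rightarrow X$ for some $r$.
\end{proposition}
\begin{proof}
By general position, we may assume that the given map $F$ is simplicial and injective on each simplex. Let $T$ be the triangulation of $X$ and let $Y$ be its $(n-1)$-skeleton. Call an $n$-simplex of the source positive or negative according to whether $F$ preserves or reverses its orientation.

We first push the negative simplices close to $Y$. Using an ordering of the vertices of $T$, identify each $n$-simplex $\tau$ with $\{ 0 \le t_1 \le \ldots \le t_n \le 1 \}$. For $m > n+1$, cut it along the hyperplanes on which some $t_i$ or $t_i - t_j$ lies in $\frac{1}{m} \Z$. This gives a subdivision $T_m$ of $T$ with mesh $O(1/m)$, in which the number of simplices at a vertex is bounded independently of $m$. The points of $\tau$ whose barycentric coordinates are all at least $1/m$ form a ball $\tau' \subset \Int(\tau)$, which is a subcomplex of $T_m$.

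There are more positive than negative simplices over $\tau$. Pair each negative one with a different positive one. For each pair, remove the two preimages of $\Int(\tau')$ and identify the boundary spheres using $F$. These are $0$-surgeries. Doing this for all $\tau$ gives a map $F_m : P_m \rightarrow X$, where we subdivide $P_m$ by the preimages of the simplices of $T_m$. Over each $\tau$, at least one of the original positive simplices is untouched.

For each negative simplex $\sigma$ of $P_m$, choose a thin regular neighborhood $B_\sigma$ of $F_m(\sigma)$, so that disjoint simplices of $T_m$ have disjoint neighborhoods. The balls $B_\sigma$ have diameter $O(1/m)$ and lie within distance $O(1/m)$ of $Y$. There is an integer $C$, independent of $m$, so that each member of the indexed family $\{B_\sigma\}$ meets at most $C$ members.

Put $k = n + nC + 1$. By general position, there are orientation-preserving PL homeomorphisms $h_1, \ldots, h_k$ of $X$ so that no point lies in more than $n$ of the sets $h_a(Y)$. Choose closed neighborhoods $U_a$ of $h_a(Y)$ with the same property. Let $P$ be the disjoint union of the $P_{m_a}$, for integers $m_1, \ldots, m_k$ to be chosen, and define $\Phi : P \rightarrow X$ to be $h_a \circ F_{m_a}$ on the $a$-th copy. Let ${\mathcal B}_a$ be the $h_a$-image of the family of balls for this copy. From now on, $B_\sigma$ denotes the image ball.

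Given finitely many closed subsets of $X$, those that meet a set of sufficiently small diameter have a common point. Hence we can successively take $m_1, \ldots, m_k$ so large that each ball in ${\mathcal B}_a$ lies in $U_a$, meets at most $n$ of the sets $U_b$, and meets at most $C$ balls of ${\mathcal B}_b$ for each $b \le a$. List the balls of ${\mathcal B}_1$, then those of ${\mathcal B}_2$, and so on. Each ball meets at most $nC$ earlier ones. By the choice of $k$, we can assign indices $b(\sigma) \in \{1, \ldots, k\}$ one at a time so that $B_\sigma$ is disjoint from $U_{b(\sigma)}$, and so that intersecting balls receive different indices.

As $B_\sigma$ misses $h_{b(\sigma)}(Y)$, it lifts to a ball $\widetilde{B}_\sigma$ in the interior of an untouched positive simplex of the $b(\sigma)$-th copy. The balls $\widetilde{B}_\sigma$ are disjoint from each other and from all negative simplices.

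For each negative simplex $\sigma$, remove the interior of a smaller concentric simplex. What remains of $\sigma$ is a collar of $\partial \sigma$. Redefine $\Phi$ on this collar to be a homeomorphism onto $B_\sigma - \Int(\Phi(\sigma))$, without changing it on $\partial \sigma$. The collar now maps to the other side of $\Phi(\partial \sigma)$, so the new map preserves its orientation. Finally, remove $\Int(\widetilde{B}_\sigma)$ and glue $\partial \widetilde{B}_\sigma$ to the inner boundary of the collar, using their homeomorphisms to $\partial B_\sigma$. These are $0$-surgeries on disjoint pairs of balls, and the resulting map is positive. Restricting it to a connected component proves the proposition.
\end{proof}

\subsection{Removing the handles}

In this subsection we suppose that $X$ is simply-connected. We show that surgery on any free homotopy class of loops in a branched cover of $X$ can be realized by changing the branch locus.

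Let $q : N \rightarrow X$ be positive, with $N$ connected, and put $\Sigma = q(B_q)$. Call a point of $\Sigma$ {\em simple} if, over a neighborhood of it, $q$ is a disjoint union of homeomorphisms and one standard double cover branched along an $(n-2)$-disk. Fix a basepoint $* \in X - \Sigma$. A {\em lasso} is a loop in $X - \Sigma$ that follows a path from $*$ to near a simple point, goes around a small meridian and returns along the same path.

The monodromy of a lasso exchanges two points $x, y \in q^{-1}(*)$. Its lifts starting at $x$ and $y$ are, up to homotopy in $N$, inverse paths. Its other lifts are null-homotopic loops. For $x \neq y$, let $R(x,y)$ be the set of homotopy classes of paths in $N$ from $x$ to $y$ that are represented by lifts of lassos.

\begin{lemma} \label{lasso}
Suppose that $\deg(q) \ge 3$. After replacing $q$ by another positive map $N \rightarrow X$ of the same degree, and for a suitable basepoint, every homotopy class of paths between distinct points $x, y \in q^{-1}(*)$ lies in $R(x,y)$.
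\end{lemma}
\begin{proof}
Make $q$ simplicial and let $Z$ be the $(n-2)$-skeleton of $X$. Around an interior point of each $(n-2)$-simplex choose a small box $Q = D^2 \times D^{n-2}$ with $Q \cap Z = \{0\} \times D^{n-2}$, the boxes being disjoint. Then $q^{-1}(Q) = E \times D^{n-2}$ and $q = w \times \Id$, where $E$ is a disjoint union of disks and $w : E \rightarrow D^2$ is, on each disk, the cone on a covering of circles.

Choose a branched covering $w' : E \rightarrow D^2$, with the same boundary values, whose branch points have local degree two and have distinct images. Define a positive map $H : E \times [0,1] \rightarrow D^2 \times [0,1]$ by taking it to be $w'$ on the bottom, $w$ on the top and $w \times \Id$ on the sides, and then coning in each component. Write $D^{n-2}$ as the union of a concentric ball $D_0$ and a collar $[0,1] \times S^{n-3}$. Replace $q$ by $w' \times \Id$ on $E \times D_0$ and by $H \times \Id$ on $E \times [0,1] \times S^{n-3}$. This gives a positive map $q'$ that equals $q$ outside of the preimages of the open boxes. Take $*$ outside of $Z$ and the boxes. From now on, lassos refer to $q'$.

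A path in $N$ between points over $*$ can be moved off $q^{-1}(Z)$. As $X$ is simply-connected, its $q$-image is homotopic in $X - Z$ to a product of conjugates of the loops $(\partial D^2 \times \{0\})^{\pm 1}$, by paths that avoid the open boxes. We lift this homotopy by $q$. Over the resulting loop, $q$ and $q'$ agree. Each factor is homotopic, in the complement of the branch values of $q'$, to a product of lassos. Lifting by $q'$, we conclude that every class of paths between points over $*$ is a product of elements of the sets $R(\cdot, \cdot)$.

We have $R(y,x) = R(x,y)^{-1}$. Also, for distinct $x$, $y$ and $z$,
\begin{equation} \label{merge}
R(x,y) \, R(y,z) \subset R(x,z).
\end{equation}
To see this, let $e_1 \in R(x,y)$ and $e_2 \in R(y,z)$ come from lassos $l_1$ and $l_2$. Then the lift of the lasso $l_1 l_2 l_1^{-1}$ starting at $x$ represents $e_1 e_2$. A shortest product joining two distinct points visits no point twice, so (\ref{merge}) implies that each $R(x,y)$ is nonempty.

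It remains to shorten any product $e_1 \cdots e_j$, with $j \ge 2$, that joins distinct points. We can do so by (\ref{merge}) unless the product alternates between two points $x$ and $y$, in which case $j \ge 3$. Choose a third point $z$ over $*$ and an element $e \in R(y,z)$. Successive applications of (\ref{merge}) give $e_3 e \in R(x,z)$, $e_2 e_3 e \in R(y,z)$, $e_1 e_2 e_3 e \in R(x,z)$ and $e_1 e_2 e_3 \in R(x,y)$. The lemma follows.
\end{proof}

\begin{proposition} \label{handles}
If $r \ge 1$ and there is a positive map $q : N_r \rightarrow X$ of degree at least three then there is a positive map $N_{r-1} \rightarrow X$ of the same degree.
\end{proposition}
\begin{proof}
Modify $q$ as in Lemma \ref{lasso}. Choose distinct $x, y \in q^{-1}(*)$, a path $e$ from $x$ to $y$, and a loop $u$ at $x$ that is freely homotopic to the circle $S^1 \times \{ pt \}$ in the last summand of $N_r$. There are lassos whose lifts represent $e$ and $ue$. Their tails join to form a path $\alpha$ between simple points. By general position, we may assume that $\alpha$ is an embedded arc that meets $\Sigma$ only at its endpoints.

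Let $Q$ be a thin regular neighborhood of $\alpha$. The pair $(Q, Q \cap \Sigma)$ is the product of $D^{n-2}$ with a $2$-disk containing two marked points. The monodromy around each point is the transposition of $x$ and $y$. Hence one component $W$ of $q^{-1}(Q)$ is the product of $D^{n-2}$ with an annulus, doubly covering $Q$. Its core circle is the double of $\alpha$, which is freely homotopic to $u$. We can identify $W$ with $S^1 \times D^{n-1} \subset \R^2 \times \R^{n-1}$ so that the covering involution $\iota$ changes the sign of one coordinate in each factor.

Put $W' = D^2 \times S^{n-2}$, so that $W \cup W' = \partial(D^2 \times D^{n-1}) = S^n$. The involution $\iota$ acts on this sphere as a rotation about an unknotted $(n-2)$-sphere, so $S^n/\iota$ is a PL sphere. As $W/\iota = Q$ is a ball, the complementary piece $W'/\iota$ is also a ball. Extend the identity map of their common boundary to a homeomorphism $W'/\iota \rightarrow Q$. We can then replace $W \rightarrow Q$ by $W' \rightarrow Q$ without changing boundary values. This gives a positive map $N' \rightarrow X$ of the same degree, where $N' = (N_r - \Int(W)) \cup W'$.

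Since $n \ge 4$, homotopic embedded circles are ambient isotopic. Hence we can identify $N_r$ with $N_{r-1} \# (S^1 \times S^{n-1})$ so that $W$ is the product of $S^1$ with a hemisphere. Then $S^1 \times S^{n-1}$ is the double of $W$, and replacing one half by $W'$ turns it into $W \cup W' = S^n$. Thus $N'$ is PL homeomorphic to $N_{r-1}$.
\end{proof}

\begin{corollary} \label{sphere}
If $X$ is a simply-connected PL rational homology sphere of dimension $n \ge 4$ then there is a positive map $S^n \rightarrow X$.
\end{corollary}
\begin{proof}
The rational Hurewicz theorem gives a map $S^n \rightarrow X$ of positive degree. By Proposition \ref{folds}, there is a positive map $N_r \rightarrow X$. The cyclic threefold cover of $N_r$, branched along an unknotted $(n-2)$-sphere in a ball, is $N_{3r}$. Compose with it and apply Proposition \ref{handles} repeatedly.
\end{proof}

\section{The classification} \label{class}

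In this section we prove the main result and make it explicit for simply-connected $4$-manifolds.

\subsection{The general case}

\begin{proposition} \label{main}
Let $M$ be a closed connected oriented Riemannian manifold of dimension $n \ge 3$, with universal cover $\widetilde{M}$. \\
a. There is a uniformly quasiregular self-map of $M$ of degree greater than one if and only if $M$ is a Euclidean quotient or $\widetilde{M}$ is a rational homology sphere. \\
b. If $\widetilde{M}$ is not a rational homology sphere then every such map is of Latt\`es type.
\end{proposition}
\begin{proof}
Propositions \ref{measure} and \ref{rigid} give part b, and hence the necessity in part a.

Suppose that $M$ is a Euclidean quotient, with $\Gamma$ and $\phi$ as in Definition \ref{lattes}. Let $L \subset \Gamma$ be the lattice of translations and put $G = \Gamma/L$. As in \cite{ES}, since $|G|$ annihilates $\HH^1(G; \R^n/L)$, we can choose the origin so that the translational parts of all elements of $\Gamma$ lie in $|G|^{-1} L$. Then $A = (|G|+1) \Id$ satisfies $A \Gamma A^{-1} \subset \Gamma$. For any similarity with this property, the map defined by $f \circ \phi = \phi \circ A$ is uniformly quasiregular \cite{AKP,Ma}, \cite[Chapter 21]{IM2}. Its degree equals the degree of $A$ on $\R^n/L$, which is greater than one.

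Suppose now that $\widetilde{M}$ is a rational homology sphere. With respect to smooth triangulations, a positive map is Lipschitz and its Jacobian has a positive lower bound, so it is quasiregular. Hence there is a nonconstant quasiregular map $q : S^n \rightarrow \widetilde{M} \rightarrow M$. Here we use Corollary \ref{sphere} if $n \ge 4$, and Perelman's solution of the Poincar\'e conjecture if $n = 3$. By \cite{Al}, there is also a positive map $s : M \rightarrow S^n$, which we can take to have degree greater than one.

Martin and Peltonen showed that any nonconstant quasiregular self-map of $S^n$ can be written as $u \circ h$, where $h$ is a quasiconformal homeomorphism of $S^n$ and $u$ is uniformly quasiregular \cite{MP}. Write $s \circ q = u \circ h$ in this way and put $f = q \circ h^{-1} \circ s$. Then $\deg(f) > 1$ and
\begin{equation}
f^m = q \circ h^{-1} \circ u^{m-1} \circ s.
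\end{equation}
Thus $f$ is uniformly quasiregular.
\end{proof}

\begin{corollary} \label{ring}
Suppose that $M$ has a uniformly quasiregular self-map $f$ of degree greater than one and that $\widetilde{M}$ is not a rational homology sphere. Then the Julia set of $f$ is $M$. Furthermore, $M$ is homeomorphic to the quotient of a flat torus by a finite group $G$ of isometries, and $\HH^*(M; \R)$ is the algebra of $G$-invariants in $\Lambda^*(\R^n)$.
\end{corollary}
\begin{proof}
The map $\phi$ induces a homeomorphism $(\R^n/L)/G \rightarrow M$. As $A$ is expanding and $\Gamma$ is cocompact, any nonempty open set is mapped onto $M$ by all high iterates of $f$. Hence the iterates are nowhere a normal family.
\end{proof}

\subsection{The case of a simply-connected $4$-manifold}

\begin{proposition}
A closed simply-connected topological $4$-manifold has a smooth structure that carries a uniformly quasiregular map of degree greater than one if and only if it is homeomorphic to $S^4$, $\C P^2$ or $S^2 \times S^2$.
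\end{proposition}
\begin{proof}
The sphere is covered by Proposition \ref{main}. We have $S^2 = T^2/\{\pm 1\}$, and $\C P^2$ is the symmetric square of $S^2$. Hence $S^2 \times S^2$ and $\C P^2$ are quotients of a flat $4$-torus by finite groups of orientation-preserving isometries. An invariant triangulation makes each quotient into a PL $4$-manifold, which is smoothable, and makes the quotient map positive. Thus these manifolds are Euclidean quotients.

Conversely, suppose that $M$ carries such a map. If $b_2(M) \le 1$ then $M$ is homeomorphic to $S^4$ or $\C P^2$, since it is smooth \cite{Fr}. Suppose that $b_2(M) \ge 2$. By Proposition \ref{main}, $M$ is homeomorphic to $\R^4/\Gamma$.

Call an element of $\Gamma$ a rotation if its fixed set is a $2$-plane. Any other nontrivial element has at most one fixed point. Let $\Gamma_0$ be the normal subgroup generated by the rotations. Over the complement of a finite subset of $M$, the map $\R^4/\Gamma_0 \rightarrow M$ is a connected covering with group $\Gamma/\Gamma_0$. That complement is simply-connected, so $\Gamma = \Gamma_0$.

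A rotation through an angle $\theta$ in the $(e_1, e_2)$-plane acts on $\Lambda^2_\pm(\R^4)$ as a rotation through $\theta$ about the axis $e_1 \wedge e_2 \pm e_3 \wedge e_4$. By Corollary \ref{ring}, it follows that $b_2^\pm(M) \le 1$. Hence $b_2^+(M) = b_2^-(M) = 1$, and all rotations in $\Gamma$ have the same two axes. These axes determine an orthogonal splitting $\R^4 = \R^2 \times \R^2$ in which each rotation acts on only one factor. Thus $\Gamma = \Gamma_1 \times \Gamma_2$ and $M$ is a product of closed oriented surfaces. As $M$ is simply-connected, both are spheres.
\end{proof}

\noindent
{\bf Remark : } In particular, $\C P^2 \# \C P^2$ and $\C P^2 \# \overline{\C P^2}$ carry no uniformly quasiregular maps of degree greater than one, although they receive nonconstant quasiregular maps from $\R^4$ \cite{PZ}. On the other hand, Proposition \ref{main} gives such maps on the $5$-manifold $SU(3)/SO(3)$ and on every smooth homotopy $4$-sphere.

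\end{document}
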